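\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{asmp}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\err}{err}

\title[Euler equations for a Hamiltonian chain without noise]{Euler equations and absence of ballistic heat transport in a smooth Hamiltonian chain without noise}
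\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a chain of classical oscillators in the plane with two alternating nearest neighbour potentials. We construct $C^\infty$ potentials for which the purely Hamiltonian dynamics has a hydrodynamic limit: local equilibrium propagates, and the stretch, momentum and energy follow the compressible Euler equations as long as their solution is smooth. The potentials do not depend on the number of particles, and no weak coupling or low density limit is taken. In particular, heat does not travel ballistically in these chains. The proof combines a uniform estimate for chains with very degenerate noise with an iterative replacement of this noise by thin potential barriers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
We study a closed chain of $2N$ oscillators moving in the plane, with the Hamiltonian
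\begin{equation}\label{H}
H=\sum_{j\in\Z/2N\Z}\Big(\frac{|p_j|^2}{2}+V_j(r_j)\Big),\qquad r_j=q_{j+1}-q_j,
\end{equation}
where $V_j=V$ for even $j$ and $V_j=U$ for odd $j$. One may think of diatomic molecules with internal potential $V$, joined by springs with potential $U$. As usual, we take $p_j,r_j\in\R^2$ as independent variables, so that
\begin{equation}\label{eq}
\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=\nabla V_j(r_j)-\nabla V_{j-1}(r_{j-1}).
\end{equation}
These equations contain no noise, damping or external force.

Suppose that the chain starts in a local equilibrium which varies on the length scale $N$. Statistical mechanics predicts that it stays in local equilibrium on times of order $N$, and that the stretch $\rho$, momentum $2u$ and energy $e$ per molecule solve the Euler equations in Lagrangian coordinates,
\begin{equation}\label{Euler0}
\p_t\rho=\p_xu,\qquad 2\p_tu=\p_x\tau,\qquad \p_te=\p_x(u\cdot\tau).
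\end{equation}
Here $\tau$ is the equilibrium tension, a function of $\rho$ and $e-|u|^2$.

Our main result, Theorem~\ref{t:main}, proves this prediction for a dense set of smooth potentials $V$, where $U$ is any potential satisfying a mild anharmonicity condition. One potential $V$ serves for all smooth solutions of \eqref{Euler0}, and the limit holds along the full sequence $N\to\infty$. In Corollary~\ref{c:heat} we deduce that at constant tension a temperature profile does not move on times of order $N$.

The problem of deriving the Euler equations from Hamiltonian mechanics goes back to Morrey \cite{Mo}. For non-integrable systems at fixed density, the known proofs add noise to the dynamics. This was done by Olla, Varadhan and Yau \cite{OVY} for a gas and by Braxmeier-Even and Olla \cite{BO} for a chain, using the relative entropy method of Yau \cite{Y}. The noise is needed to show that the stationary states of the infinite system are mixtures of Gibbs states \cite{FFL,LO}. Without noise, hydrodynamic limits are known for solvable models, such as hard rods \cite{BDS} and harmonic chains with equal or random masses \cite{DPST,BHO}, and for hard spheres in a dilute limit \cite{DHM}. Canestrari, Liverani and Olla \cite{CLO} obtain the heat equation for a harmonic chain in an external chaotic field whose speed grows with $N$. They record the derivation of the Euler equations from a deterministic Hamiltonian dynamics as an open problem. To our knowledge, Theorem~\ref{t:main} is the first such derivation for a fixed smooth anharmonic Hamiltonian. The price is that $V$ is constructed rather than given, and we do not control the growth of its derivatives at infinity.

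The proof has two parts. First we add a noise which acts only inside molecules that are stretched beyond some large radius $R$. We show that this is enough for the Euler limit, and that the convergence is uniform under the addition to $V$ of arbitrary thin barriers of bounded height near a given finite family of segments. Then we replace the noise, one square of the $r$-plane at a time, by barriers which imitate it. The uniformity gives a threshold $N_k$, known before the barriers are chosen, above which the remaining noise ensures the Euler behaviour. For the finitely many $N\le N_k$ the imitation can be made as accurate as we wish. In the limit no noise is left, and $V$ is smooth because each bounded set receives finitely many barriers.

The first part builds on \cite{Y,OVY,FFL}. The imitation of a Markov process by small random obstacles is an idea of Gallavotti \cite{G}; see also \cite{S}. The iteration is in the spirit of the constructions of Anosov and Katok \cite{AK} and of Armstrong and Vicol \cite{AV}.

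\subsection{Motivation: heat transport in chains}
Dymov, Lokutsievskiy and Sarychev \cite{DLS} showed how damping of one particle controls the energy of a whole chain: repeated differentiation along the flow carries the dissipation from site to site. Their work, like \cite{CEW}, is motivated by the mixing problem for chains between heat baths \cite{EPR,CEHR,CE} and ultimately by the Fourier law \cite{BLR}. Behind these questions lies a more basic one. Does a long chain, whose bulk feels no bath, reach local equilibrium by its own dynamics, and does it then stop conducting heat ballistically? For the homogeneous harmonic chain the answer is no. We give smooth anharmonic chains for which it is yes. Propagation along the chain is again a main tool, now applied to vector fields, as in \cite{EPR,CEHR}, and in infinite volume.

\subsection{Organization of the text}
In Section~\ref{s:stat} we classify the stationary states of an infinite chain with degenerate noise. In Section~\ref{s:osc} we state the main theorem and prove the uniform estimate for chains with noise. In Section~\ref{s:remove} we remove the noise and prove the theorem. Section~\ref{s:F} discusses the limits of the method and the Fourier law.

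\section{Stationary states and degenerate noise}\label{s:stat}

\subsection{Gibbs states and an ergodic theorem}
We call a potential $V$ {\it tame} if $V(r)-|r|^2/2$ is smooth and bounded together with each of its derivatives. We call it {\it non-degenerate} if $\det V''\ne0$ almost everywhere. The potential $U$ is fixed throughout the paper.

\begin{asmp}\label{a:U}
The potential $U$ is tame and non-degenerate, and for almost every $(r,r')$ the vectors $(\p^\alpha\nabla U(r),\p^\alpha\nabla U(r'))$, $|\alpha|\ge1$, span $\R^4$.
\end{asmp}

For example, let $U=|r|^2/2+g$, where $g\not\equiv0$ is real analytic and vanishes at infinity with all its derivatives. Then $\det U''$ is analytic and tends to $1$. If $(a,b)$ is orthogonal to the above vectors for some $r\ne r'$, then $a\cdot\nabla U(r+\cdot)+b\cdot\nabla U(r'+\cdot)$ is constant. So $b=-a$, and $a\cdot\nabla g$ is periodic, hence zero. This forces $a=0$, and Assumption~\ref{a:U} holds.

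We group the variables into cells $z_i=(r_{2i},r_{2i+1},p_{2i},p_{2i+1})$. The internal variables of the $i$-th molecule are
\[
y_i=r_{2i},\qquad v_i=p_{2i+1}-p_{2i}.
\]
Let $e_i=\frac12|p_{2i}|^2+\frac12|p_{2i+1}|^2+V(r_{2i})+U(r_{2i+1})$ and
\begin{align*}
\xi_i&=(r_{2i}+r_{2i+1},\ p_{2i}+p_{2i+1},\ e_i),\\
J_i&=\big(p_{2i},\ \nabla U(r_{2i-1}),\ p_{2i}\cdot\nabla U(r_{2i-1})\big).
\end{align*}
Equations \eqref{eq} give the conservation laws
\begin{equation}\label{cons}
\dot\xi_i=J_{i+1}-J_i .
\end{equation}
It will be essential that the currents $J_i$ do not involve $V$.

For $\la=\beta(\tau,u,-1)\in\R^5$ with $\beta>0$ and $\tau,u\in\R^2$, the Gibbs state $\mu_\la$ is the product measure with density $\exp(\la\cdot\xi_i-\Theta(\la))$ in each cell. Here $\Theta=\Theta_V$ is the normalizing function, and $D^2\Theta>0$. Putting $\Psi(\la)=\beta\,\tau\cdot u$, we have
\begin{equation}\label{thermo}
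\mu_\la(\xi_0)=\nabla\Theta(\la),\qquad \mu_\la(J_0)=(u,\tau,u\cdot\tau)=\nabla\Psi(\la).
\end{equation}

We write $\Ent(\cdot|\cdot)$ for relative entropy. For a measure $\nu$ on $(\R^8)^\Z$, invariant under shifts by one cell, $\fs(\nu|\mu_\la)$ denotes the relative entropy per cell. Recall that it is the supremum over $n$ of $1/n$ times the relative entropy of the marginals on $n$ cells, and that it is additive over the ergodic decomposition \cite[Ch.~14, 15]{Geo}. If it is finite, then $\nu$ has absolutely continuous marginals and finite second moments.

Fix $R,c>0$ and a finite, possibly empty, union $\Sigma\subset\{|y|<R\}$ of disjoint closed segments. Note that $\R^2\setminus\Sigma$ is connected. We call the cell $z_i$ {\it active} if $|y_i|>R$ and $0<|v_i|<c$. A {\it test function} is a smooth compactly supported function of finitely many cells, which vanishes when one of the corresponding $y_i$ is close to $\Sigma$. With $\p_{q_j}=\p_{r_{j-1}}-\p_{r_j}$, the Liouville operator of the infinite chain is
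\[
A=\sum_j\big(p_j\cdot\p_{q_j}-\p_{q_j}H\cdot\p_{p_j}\big).
\]

\begin{prop}\label{p:erg}
Let $V$ be tame and non-degenerate. Let $\nu$ be a shift-invariant probability measure with $\fs(\nu|\mu_\la)<\infty$ for some $\la$. Assume that

(i) $\int A\phi\,d\nu=0$ for every test function $\phi$;

(ii) the restriction of $\nu$ to the event that $z_0$ is active is invariant under the rotations of $v_0$ at fixed $p_0+p_1$.

\noindent Then almost every ergodic component of $\nu$ either is a Gibbs state or has no active cells.
\end{prop}

Nothing is assumed about the behaviour of a molecule at $\Sigma$.

\subsection{Proof of Proposition~\ref{p:erg}}
\ 

\step1 Let $Y$ be a smooth vector field involving finitely many cells, and let $\cO$ be an open set defined by finitely many cells. We say that $Y$ is {\it neutral} in $\cO$ if
\begin{equation}\label{neutral}
\int\dv(\phi Y)\,d\nu=0
\end{equation}
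for every test function $\phi$ which is supported in $\cO$ and whose variables include all these cells. This means that $Y$ annihilates the densities of all large marginals of $\nu$, as distributions away from $\Sigma$. So neutrality is a local property. It is preserved by commutators and by linear combinations with smooth coefficients depending on finitely many cells. Since the marginals are absolutely continuous, dominated convergence gives the following rule.

\smallskip
$(*)$ In \eqref{neutral} one may remove the cutoffs in the variables which $Y$ does not change, and multiply $\phi$ by a bounded measurable function of these variables, as long as the integrand has an integrable bound.
\smallskip

If $Y$ is neutral in $\cO$, then so is $[A,Y]$. This follows from (i), $(*)$ and the identity
\[
\dv(\phi[A,Y])=A\dv(\phi Y)-\dv((A\phi)Y),
\]
which holds because $A$ is divergence free.

\step2 For two particles $j\ne k$ put $w=p_j-p_k$ and $D=\p_{q_j}-\p_{q_k}$. Let $\p_w$ be the gradient at fixed $p_j+p_k$, and let
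\[
\cR_{jk}=w^\perp\cdot\p_w,\qquad A^1_{jk}=\tfrac12w\cdot D-(DH)\cdot\p_w .
\]
The field $A-A^1_{jk}$ neither depends on $w$ nor changes it. Hence
\[
[\cR_{jk},A]=\tfrac12w^\perp\cdot D+(DH)^\perp\cdot\p_w,\qquad [\cR_{jk},[\cR_{jk},A]]=-A^1_{jk}.
\]
Where $w\ne0$, these two fields and $\cR_{jk}$ are independent. So they span all the combinations of $D$ and $\p_w$ which annihilate $H$. If $\cR_{jk}$ is neutral in an open set, then $A^1_{jk}$ is neutral there, and so are all these combinations on the part where $w\ne 0$.

\step3 Let $\cO$ be the set where $z_0$ is active. By (ii), $\cR_{10}$ is neutral in $\cO$. We claim that so is $\cR_{jk}$ for all distinct $j,k\ge2$.

We use the kinetic energy $|v_0|^2/4$ as a reservoir. For a field $Y$ which neither depends on $v_0$ nor changes it, put
\[
\widehat Y=Y-(YH)\,\frac{2v_0}{|v_0|^2}\cdot\p_{v_0},\qquad\text{so that}\quad \widehat YH=0.
\]
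Let $\cZ$ consist of those $Y$ for which $\widehat Y$ is neutral in $\cO\cap\{r\in G\}$, for some open set $G$ of full measure in the space of finitely many $r_j$. The field $A^0=A-A^1_{10}$ does not involve $v_0$ and conserves the energy. Therefore
\[
[\widehat Y,\widehat{Y'}]=\widehat{[Y,Y']},\qquad [A^0,\widehat Y]=\widehat{[A^0,Y]}.
\]
By Steps 1 and 2, $\cZ$ is closed under commutators, under $[A^0,\cdot]$, and under linear combinations with coefficients independent of $v_0$. It also contains both components of $D=\p_{q_1}-\p_{q_0}$.

Put $\p_*=\frac12(\p_{p_0}+\p_{p_1})$. The field $D$ shifts $r_{-1}$ and $r_1$ by equal amounts, and it also shifts $r_0$, on which $A^0$ does not depend. The terms of $A^0$ that depend on $r_{\pm1}$ are
\[
\nabla U(r_{-1})\cdot(\p_{p_{-1}}-\p_*)+\nabla U(r_1)\cdot(\p_*-\p_{p_2}).
\]
Commuting $A^0$ repeatedly with the components of $D$, we get the same expression with $\nabla U$ replaced by $\p^\alpha\nabla U$, $|\alpha|\ge1$. By Assumption~\ref{a:U}, the components of $\p_{p_2}-\p_*$ belong to $\cZ$. Their commutators with $A^0$ are the components of $\p_{q_2}-\frac12(\p_{q_0}+\p_{q_1})$. Subtracting $D/2$, we find $\p_{q_2}-\p_{q_1}$ in $\cZ$.

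We proceed by induction on $j\ge1$. Modulo fields already obtained, the commutator of $\p_{q_{j+1}}-\p_{q_j}$ with $A^0$ equals $\pm V_{j+1}''(r_{j+1})(\p_{p_{j+2}}-\p_{p_{j+1}})$. By non-degeneracy, $\p_{p_{j+2}}-\p_{p_{j+1}}$ is in $\cZ$. One more commutator with $A^0$ gives $\p_{q_{j+2}}-\p_{q_{j+1}}$.

Thus $\cR_{jk}\in\cZ$ for distinct $j,k\ge2$. This field conserves the energy, so $\widehat\cR_{jk}=\cR_{jk}$. It does not change the positions, so by $(*)$ we can drop the condition $r\in G$. The claim is proved.

\step4 Let $\chi$ be the indicator of the set of active cells. Let $Y$ be one of the divergence free fields $\cR_{jk}$, $A^1_{jk}$, where $j,k\ge4$. By Steps 2, 3 and rule $(*)$,
\[
\int\chi(z_0)\,Y\phi\,d\nu=0
\]
for test functions $\phi$ whose variables include those changed by $Y$ but not $z_0$. A shift-invariant event coincides almost surely with an event depending only on cells far to the right. By $(*)$ its indicator can be inserted in the integral. So these identities and their shifts hold for almost every ergodic component $\nu'$.

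Suppose that $\nu'(\chi(z_0))>0$. We place the active cell at $-i$ and average over large $i$. The ergodic theorem gives
\begin{equation}\label{two}
\int\cR_{jk}\phi\,d\nu'=\int A^1_{jk}\phi\,d\nu'=0\qquad\text{for all }j\ne k .
\end{equation}

\step5 By the first identity in \eqref{two}, $\nu'$ is invariant under the rotations of $p_j-p_k$. Rotation by $\pi$ exchanges $p_j$ and $p_k$. By de Finetti's theorem and ergodicity, the momenta are i.i.d.\ and independent of the positions. Their common law is invariant under elastic collisions, so it is Maxwellian, with some mean $u$ and temperature $T$. By absolute continuity $T>0$.

Apply the second identity to $(p_j-p_k)\varphi(r)$, removing the cutoff in the momenta. We obtain
\begin{equation}\label{DLR}
\int\big(T\,Y\varphi-(YH)\varphi\big)\,d\nu'=0
\end{equation}
for $Y=\p_{q_j}-\p_{q_k}$, and hence for linear combinations of such fields. In particular, we may take
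\[
Y=\p_{r_m}-\tfrac12(\p_{r_{m+n}}+\p_{r_{m-n}})=\tfrac12\sum_{j=m+1}^{m+n}(\p_{q_j}-\p_{q_{j-n}}),
\]
with $n$ large and $m+n$ odd. The bonds $m\pm n$ carry the potential $U$, and $\Sigma$ imposes no restriction on them. So we can remove the cutoffs in these two bonds and in the bonds which $Y$ does not change, and take $\varphi$ independent of $n$. Averaging \eqref{DLR} over $n$, we find
\[
\int\big(T\,\p_{r_m}\varphi-(\nabla V_m(r_m)-\tau)\varphi\big)\,d\nu'=0,\qquad \tau=\nu'(\nabla U(r_1)),
\]
for all $m$. Thus the joint density of finitely many $r_m$, multiplied by $\exp\big(T^{-1}\sum(V_m(r_m)-\tau\cdot r_m)\big)$, has zero gradient on the set where no $y_i$ lies in $\Sigma$. This set is connected and has full measure. Hence $\nu'$ is a Gibbs state. \qed

\section{Chain of oscillators}\label{s:osc}

\subsection{Euler limit and heat transport}
Let $\T=\R/\Z$. By \eqref{thermo}, equations \eqref{Euler0} can be written for $\la=\la(t,x)$, $x\in\T$, as
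\begin{equation}\label{Euler}
\p_t\nabla\Theta(\la)=\p_x\nabla\Psi(\la).
\end{equation}
This system is symmetric hyperbolic, so smooth initial data have smooth local solutions. With a profile $\la(t,x)$ we associate the local Gibbs densities
\[
\psi_t^N=\prod_{i\in\Z/N\Z}\exp\big(\la(t,i/N)\cdot\xi_i-\Theta(\la(t,i/N))\big).
\]
We denote by $X_s$ the state of the chain at time $s$. We start from the density $\psi_0^N$ and write $f^N_t$ for the density of $X_{Nt}$.

\begin{thm}\label{t:main}
Let $U$ satisfy Assumption~\ref{a:U}, let $V^0$ be tame, $\delta>0$ and $m_0\in\mathbb N$. There is a potential $V\in C^\infty(\R^2)$, satisfying
\[
\sup_{\R^2}|V-V^0|\le\delta,\qquad \|V-V^0\|_{C^{m_0}(|r|\le m_0)}\le\delta,
\]
with the following property. For every $C^2$ solution $\la$ of \eqref{Euler} on $[0,t_*]\times\T$, the Hamiltonian dynamics \eqref{eq} satisfies
\begin{equation}\label{main}
\lim_{N\to\infty}\ \sup_{0\le t\le t_*}\ \frac1N\Ent(f_t^N|\psi_t^N)=0 .
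\end{equation}
Consequently, for every $t\le t_*$ and $\varphi\in C(\T)$,
\begin{equation}\label{LLN}
\frac1N\sum_i\varphi(i/N)\,\xi_i(X_{Nt})\to\int_\T\varphi(x)\,(\rho,2u,e)(t,x)\,dx
\end{equation}
in probability, where $(\rho,2u,e)=\nabla\Theta(\la)$.
\end{thm}

Since $H$ is smooth and proper, \eqref{eq} has a global smooth flow. The only randomness in the theorem is that of the initial data.

\begin{cor}\label{c:heat}
Let $V$ be as in Theorem~\ref{t:main}. Start from local equilibrium with zero velocity, constant tension and an arbitrary positive $C^2$ temperature profile. Then for every $t>0$ and $\varphi\in C(\T)$,
\[
\frac1N\sum_i\varphi(i/N)\big(e_i(X_{Nt})-e_i(X_0)\big)\to0\quad\text{in probability.}
\]
\end{cor}

\begin{proof}
For this profile $\nabla\Psi(\la)=(0,\tau,0)$ is constant. So it is a stationary solution of \eqref{Euler}, and \eqref{LLN} applies for all $t$.
\end{proof}

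From now on all the potentials $V$ stay within $\delta$ of $V^0$. In particular, $|V(r)-|r|^2/2|$ is bounded uniformly. We put $c=\sqrt\delta$.

\subsection{Chains with noise}
Fix unit vectors $n_1,n_2$ whose angle is an irrational multiple of $\pi$. Let $\theta_{il}$, $l=1,2$, be the map which reverses $n_l\cdot v_i$ and keeps $n_l^\perp\cdot v_i$, $p_{2i}+p_{2i+1}$ and all the other variables.

A {\it model} $\fm=(V,\sigma_1,\sigma_2)$ consists of a tame potential $V$ and two bounded, almost everywhere continuous functions $\sigma_l\ge0$ on $\R^2$, equal to $1$ outside a compact set. It defines the Markov process with the generator
\[
L=A+S,\qquad S\phi=\sum_{i,l}\gamma_l(z_i)(\phi\circ\theta_{il}-\phi),
\]
where
\[
\gamma_l(z_i)=\sigma_l(y_i)\,|n_l\cdot v_i|\,\mathbf 1_{|n_l\cdot v_i|<c}.
\]
The jumps preserve the Lebesgue measure and each $\xi_i$. So the conservation laws \eqref{cons} remain valid pathwise.

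For an arbitrary profile $\la$, not necessarily a solution, we set
\begin{align*}
h_N^\fm(\la,t)&=\frac1N\,\E\big[\log\psi^N_0(X_0)-\log\psi^N_t(X_{Nt})\big],\\
\err_V(\la,t)&=\sup_{[0,t]\times\T}\big|D^2\Theta_V(\la)\,\p_t\la-D^2\Psi(\la)\,\p_x\la\big| .
\end{align*}
Here $\psi^N_t$ is built with the potential of $\fm$. In the absence of noise, Liouville's theorem gives
\begin{equation}\label{Liouv}
N h_N(\la,t)=\Ent(f^N_t|\psi^N_t).
\end{equation}
Let $\cK_k$ be the set of pairs $(\la,t)$ such that $0\le t\le k$, the profile $\la$ is defined on $\R\times\T$, $\beta\ge1/k$, and $\la$ and its first derivatives are bounded by $k$ and $k$-Lipschitz. This set is compact for locally uniform $C^1$ convergence of $\la$ and convergence of $t$.

Fix a model $\fm=(V,\sigma_1,\sigma_2)$, a square $Q\subset\R^2$, an index $l$, and a finite union $\Sigma$ of disjoint closed segments. We call a model $(V',\sigma_1',\sigma_2')$ an {\it $\eta$-modification} of $\fm$ in either of the following two cases.

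(a) We have $\|V'-V\|_{C^1}\le\eta$. The noise is unchanged, except that $\sigma_l'(y)=g(n_l\cdot y)$ on $Q$, where $g\ge0$ is a smooth periodic function with mean $1$ and period at most $\eta$.

(b) The noise is unchanged, and $|V'-V|+|\nabla V'-\nabla V|\le\eta$ outside the $\eta$-neighbourhood of $\Sigma$.

In case (b) no bound is imposed on the derivatives of $V'$ near $\Sigma$.

\begin{prop}\label{p:unif}
Let $V$ be non-degenerate. For each $k$ there is $\eta>0$ such that
\[
h_N^{\fm'}(\la,t)\le1/k
\]
for all $N\ge1/\eta$, all $\eta$-modifications $\fm'=(V',\sigma'_1,\sigma'_2)$ of $\fm$, and all $(\la,t)\in\cK_k$ with $\err_{V'}(\la,t)\le\eta$.
\end{prop}

\subsection{Proof of Proposition~\ref{p:unif}}
Suppose that the assertion fails along a sequence $\eta\to0$, with lengths $N\to\infty$, potentials $V_N$ and pairs $(\la^N,t_N)$. We may assume that $(\la^N,t_N)\to(\la,t_*)$. Since $V_N\to V$ in measure and boundedly, $\Theta_{V_N}\to\Theta_V$ locally uniformly with all derivatives. Thus $\la$ solves \eqref{Euler} for the potential $V$ on $(0,t_*)$. We write $h_N(t)=h_N^{\fm'}(\la^N,t)$, and we will show that $h_N(t_N)\to0$.

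Choose $R$ so that $Q$, $\Sigma$ and the set where $\sigma_1$ or $\sigma_2$ differs from $1$ lie in $\{|y|<R\}$. The constants $C$ below do not depend on $N$.

\step1 Conservation of energy gives $\E\sum_i|z_i|^2\le CN$ at all times. Differentiate $h_N$, use \eqref{cons} and sum by parts. Since $\int_\T\p_x\la^N\cdot\nabla\Psi(\la^N)\,dx=0$, we get
\begin{equation}\label{dh}
h_N'(t)=\frac1N\sum_i\E\,\Omega^N_i(t,i/N;X_{Nt})+O(1/N),
\end{equation}
where
\[
\Omega^N_i=\p_x\la^N\cdot\big(J_i-\nabla\Psi(\la^N)\big)-\p_t\la^N\cdot\big(\xi_i-\nabla\Theta_{V_N}(\la^N)\big).
\]
Note that $|\Omega_i^N|\le C(1+|z_{i-1}|^2+|z_i|^2)$. So the functions $h_N$ are uniformly Lipschitz, and along a subsequence they converge uniformly to a function $h$ with $h(0)=0$. In particular, we may assume $t_*>0$.

The flow preserves $\int f\log f$, and the jumps decrease it. The usual entropy balance reads
\begin{equation}\label{bal}
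\Ent(f_t^N|\psi_t^N)+2N\int_0^t\sum_{i,l}\mathcal D_{il}(f_s^N)\,ds\le Nh_N(t)\le CN,
\end{equation}
where $\mathcal D_{il}(f)=\int\gamma_l(z_i)(\sqrt{f\circ\theta_{il}}-\sqrt f)^2$. In particular $h\ge0$. By the Cauchy--Schwarz inequality, for bounded $\phi$,
\begin{equation}\label{CS}
\Big|\int\gamma_l(z_i)(\phi\circ\theta_{il}-\phi)f\Big|^2\le\mathcal D_{il}(f)\int\gamma_l(z_i)(\phi\circ\theta_{il}-\phi)^2f .
\end{equation}

\step2 For a local function $F$ let $F_i$ be its shift by $i$ cells, and put $\langle F\rangle=N^{-1}\sum_i\int_0^{t_N}\E F_i(X_{Nt})\,dt$. We claim that
\begin{equation}\label{trace}
\big\langle\gamma_l(z_0)\,(n_l\cdot v_0)^2\big\rangle\le C .
\end{equation}
Only the modified intensity in case (a) needs an argument. Let $G$ be the primitive of $g-1$ vanishing at $0$, so that $|G|\le C\eta$. Let $\omega$ be a smooth odd function, bounded with bounded derivative, such that $\omega(s)=s$ for $|s|\le c$ and $s\omega(s)\ge0$ for all $s$. Put
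\[
\phi=G(n_l\cdot y_0)\,\omega(n_l\cdot v_0),\qquad F=g(n_l\cdot y_0)\,(n_l\cdot v_0)\,\omega(n_l\cdot v_0)\ge0.
\]
In case (a) the forces grow at most linearly, uniformly in $N$. Hence
\[
|A\phi-F|\le C(1+|z_{-1}|+|z_0|),\qquad |S\phi|\le C\eta\,(1+F).
\]
Since $\langle L\phi\rangle=O(1/N)$, we obtain $\langle F\rangle\le C$ for small $\eta$. This implies \eqref{trace}.

\step3 Consider the joint distribution of $t$, $i/N$ and the configuration $X_{Nt}$ seen from the cell $i$, where $t$ is distributed by the Lebesgue measure and $i$ is uniform. By the energy bound it converges along a subsequence to a measure $dt\,dx\,\nu_{t,x}$, where the $\nu_{t,x}$ are shift-invariant probability measures on $(\R^8)^\Z$. We have
\begin{equation}\label{lsc}
\int_0^t\!\!\int_\T\fs(\nu_{s,x}|\mu_{\la(s,x)})\,dx\,ds\le\int_0^th(s)\,ds,\qquad t<t_*.
\end{equation}
Indeed, let $F$ be a bounded continuous function of $s$, $x$ and $n$ consecutive cells. Split its shifts into $n$ families with disjoint supports, up to boundedly many terms. Since $\psi_s^N$ is a product, the entropy inequality and \eqref{bal} give
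\[
\frac1N\sum_i\Big(\E F_i-\log\int e^{F_i}\psi^N_s\Big)\le n\,h_N(s)+O(1/N).
\]
Integrate in $s$, let $N\to\infty$, take the supremum over $F$, and let $n\to\infty$. This yields \eqref{lsc}.

Let us check that almost every $\nu_{t,x}$ satisfies the assumptions of Proposition~\ref{p:erg}. Let $\phi$ be a test function and $\zeta\in C_c^\infty((0,t_*)\times\T)$. Integration by parts in time gives
\[
\frac1N\sum_i\int\zeta(t,i/N)\,\E\,L\phi_i(X_{Nt})\,dt=O(1/N).
\]
We have $|\phi\circ\theta_{il}-\phi|\le C|n_l\cdot v_i|$. So by \eqref{bal}, \eqref{CS} and \eqref{trace}, the contribution of $S$ is $O(N^{-1/2})$. The function $A\phi$ grows at most linearly. As $\phi$ vanishes near $\Sigma$, it converges uniformly to the corresponding function for the potential $V$. This proves (i).

Next apply \eqref{CS} to a continuous local function $\phi$ whose support in $z_0$ is a compact set of active cells. On such cells the rate equals $|n_l\cdot v_0|$, which is $\theta_{0l}$-invariant and positive almost everywhere. In the limit we find that $\nu_{t,x}$, restricted to the event that $z_0$ is active, is invariant under $\theta_{01}$ and $\theta_{02}$. Their product is an irrational rotation, so (ii) follows.

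\step4 Let $\Omega=\Omega(t,x;\cdot)$ be the function $\Omega_0^N$ with $\la^N,V_N$ replaced by $\la,V$. We claim that for almost every $(t,x)$,
\begin{equation}\label{quad}
\nu_{t,x}(\Omega)\le C\,\fs(\nu_{t,x}|\mu_{\la(t,x)}).
\end{equation}
It suffices to prove this for an ergodic component $\nu'$. Write $\la=\la(t,x)$ and $\fs=\fs(\nu'|\mu_\la)$. The entropy inequality gives $|\nu'(\Omega)|\le C(1+\fs)$. So we only need to treat $\fs\le\fs_0$, where $\fs_0$ is a small constant.

A measure without active cells has $\fs\ge-\log(1-\mu_\la(z_0\text{ is active}))$, and this is bounded below uniformly in $(t,x)$. For small $\fs_0$, Proposition~\ref{p:erg} therefore gives $\nu'=\mu_{\la'}$. The function $\la'\mapsto\fs(\mu_{\la'}|\mu_\la)$ increases along the rays from $\la$ and is comparable to $|\la'-\la|^2$ near $\la$. Hence $\la'$ is close to $\la$ and $|\la'-\la|^2\le C\fs$. By \eqref{thermo},
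\[
\mu_{\la'}(\Omega)=\p_x\la\cdot\big(\nabla\Psi(\la')-\nabla\Psi(\la)\big)-\p_t\la\cdot\big(\nabla\Theta(\la')-\nabla\Theta(\la)\big).
\]
The term linear in $\la'-\la$ vanishes by \eqref{Euler}. This proves \eqref{quad}.

\step5 It remains to pass to the limit in \eqref{dh}. Multiply $\Omega_i^N$ by a continuous cutoff with compact support, equal to $1$ when $|z_{i-1}|,|z_i|\le K$. The averages of the truncated functions converge. Indeed, $V_N-V$ is bounded and tends to zero away from $\Sigma$, and the limit measure gives no mass to $\{y_0\in\Sigma\}$. The entropy inequality and the Gaussian tails of $\psi_t^N$ bound the remainder:
\[
\frac1N\sum_i\E\big[|z_i|^2\mathbf 1_{|z_i|>K}\big]\le C\,h_N(t)+\eps(K),
\]
where $\eps(K)\to0$ as $K\to\infty$, and $C$ does not depend on $K$. Let $N\to\infty$ and then $K\to\infty$. By \eqref{lsc} and \eqref{quad},
\[
h(t)\le\int_0^t\!\!\int_\T\nu_{s,x}(\Omega)\,dx\,ds+C\int_0^th(s)\,ds\le C\int_0^th(s)\,ds .
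\]
So $h=0$ on $[0,t_*]$, which is the desired contradiction. \qed

\section{Removing the noise}\label{s:remove}

\subsection{Slits, mirrors and barriers}
Let $\fm$ be a model with $\sigma_l=1$ on a unit square $Q$ whose sides are parallel or orthogonal to $n=n_l$. Let $\Sigma_m$ consist of the $m$ unit segments in $Q$, orthogonal to $n$, at distances $(i-\frac12)/m$, $1\le i\le m$, from a side. We define two auxiliary systems. In both of them $\sigma_l$ is set to zero on $Q$.

In the {\it slit system} $\fm[m]$, whenever $y_i$ hits $\Sigma_m$ with $|n\cdot v_i|<c$, we apply $\theta_{il}$ with probability $1/(m+1)$. In the {\it mirror system} $\fm[E]$, where $E\subset\Sigma_m$ is a finite union of segments, we apply $\theta_{il}$ whenever $y_i$ hits $E$ with $|n\cdot v_i|<c$. In all other cases the molecule passes through.

These systems preserve the Lebesgue measure, and the flux through $\Sigma_m$ is finite on each set $\{H\le{\rm const}\}$. We use the standard consequences of this, as for billiards \cite[Ch.~6]{CFS}. If the initial law has a density, then almost surely there are finitely many hits and jumps in finite time, and they occur at distinct times. The hits are transversal, avoid the ends of the segments, and have $|n\cdot v_i|\ne c$. Each hitting point has an absolutely continuous law on $\Sigma_m$.

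We say that a sequence of systems {\it converges} if their potentials converge in measure on bounded sets, and $\E\int_0^t\phi(X_s)\,ds$ converges for every $N$, every $t$, every bounded continuous $\phi$ and every initial density. Countably many of these conditions suffice, so the convergence is metrizable. We define $h_N^\fm$ for all our systems by the same formula.

\begin{lem}\label{l:cont}
If $\fm^j\to\fm$, then $h_N^{\fm^j}\to h_N^\fm$ uniformly on $\cK_k$ for all fixed $N$ and $k$. The functions $\err_V$ also converge uniformly on $\cK_k$.
\end{lem}

\begin{proof}
By \eqref{cons}, $h_N$ is expressed through $\la$, $\Theta_V$, $\nabla\Theta_V$ and the integrals $\E\int_0^{Nt}J_i(X_s)\,ds$. Let $(\la^j,t^j)\to(\la,t)$ in $\cK_k$. Then the initial densities converge in $L^1$. The currents are uniformly integrable, since $|J_i|\le C_N(1+|H|)$ and $H$ is conserved. So the integrals converge. The functions $\Theta_V$ converge with their derivatives, and it remains to use the compactness of $\cK_k$.
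\end{proof}

\begin{lem}\label{l:approx}
(i) $\fm[m]\to\fm$ as $m\to\infty$.

(ii) Models, slit systems and mirror systems depend continuously on the potential in the $C^1$ norm.

(iii) $\fm[m]$ is a limit of models which differ from $\fm$ only in that $\sigma_l(y)=g(n\cdot y)$ on $Q$, where $g\ge0$ is smooth, with period $1/m$ and mean $1$.

(iv) $\fm[E]$ is a limit of models with $\sigma_l=0$ on $Q$ and potential $V+B$. Here $B$ is smooth, $0\le B\le\delta/4$, and the support of $B$ lies in the interior of $Q$ and in an arbitrarily small neighbourhood of $E$.
\end{lem}

\begin{proof}
We may assume that the initial density is bounded and compactly supported. Up to a given time, a trajectory of the limit system consists almost surely of finitely many smooth arcs, separated by events of the regular kind described above. These arcs depend continuously on the initial point, on the potential, and on the times and outcomes of the events. So we can couple two systems from one event to the next, and it suffices to check the convergence for a single event. This gives (ii) at once.

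(i) Consider an arc inside $Q$ on which $\eps\le|n\cdot v_i|<c$. It crosses $\Sigma_m$ a number of times equal to $m\int|n\cdot v_i|\,dt+O(1)$. So the law of the first reflection converges to that of the first jump with the rate $|n\cdot v_i|$. By the flux formula, the expected number of reflections with $|n\cdot v_i|<\eps$ is $O(\eps^2)$, uniformly in $m$.

(iii) Let $g$ concentrate on strips of vanishing width around the slits, with mass $1/m$ on each. In the variable $\int g$, a molecule with $|n\cdot v_i|<c$ performs in a strip a telegraph process with unit speed and unit reversal rate, on an interval of length $Z=1/m$. It is reflected with probability $Z/(1+Z)=1/(m+1)$. The time spent in the strip tends to zero, so the forces have no effect there in the limit.

(iv) Near a slit $\{n\cdot y=b\}$ take
\[
B(y)=\frac\delta4\,B_1(n^\perp\cdot y)\,B_2\Big(\frac{n\cdot y-b}{\eps}\Big).
\]
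Here $B_2$ is a smooth bump with a single maximum, equal to $1$, and strictly monotone flanks. The smooth function $0\le B_1\le 1$ is supported in the interior of the part of $E$ on this slit, and equals $1$ there outside a set of small length. By the flux formula, this set is hit with small probability. Fix $B_1$ and let $\eps\to0$. During an encounter with the part where $B_1=1$, the quantities $p_{2i}+p_{2i+1}$, $n^\perp\cdot v_i$ and $(n\cdot v_i)^2/4+B(y_i)$ are conserved in the limit. So the molecule undergoes $\theta_{il}$ if $|n\cdot v_i|<\sqrt\delta=c$, and passes unchanged if $|n\cdot v_i|>c$. The duration of the encounter tends to zero.
\end{proof}

\subsection{Absence of returns}
To replace random slits by fixed mirrors, we need to know that a trajectory never meets the same point of a slit twice. We say that a slit system {\it has no returns} if, for every $N$ and every initial density, almost surely no point of $\Sigma_m$ is hit twice, whether by one molecule or by two different ones.

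\begin{lem}\label{l:generic}
Let $V$ be the potential of a model or of a slit system. By a change of $V$ which is arbitrarily small in any given $C^k$ norm, and keeps it tame, we can make $V$ non-degenerate. In the case of a slit system we can also ensure that there are no returns.
\end{lem}

\begin{proof}
Choose functions $W_1,W_2,\ldots\in C_c^\infty(\R^2)$ whose span is dense in $C_0^2(\R^2)$. Put $V_a=V+\sum a_\kappa W_\kappa$, where the $a_\kappa$ are independent and uniform on short intervals around $0$. The intervals are chosen so that the series converges, and is small, in the required norms. We show that almost every $a$ is suitable. For fixed $r$ the matrices $W_\kappa''(r)$ span all the symmetric matrices, so $\det V_a''(r)\ne0$ almost surely. Fubini's theorem gives non-degeneracy.

\step1 Regard a jump $\theta_{il'}$ of the noise as an elastic reflection from the line through the current point $y_i$ with the normal $n_{l'}$. Let $b$ be the list of the positions of these lines. For a fixed list of events, the joint law of $X_0$ and $b$ is absolutely continuous. Since all the events are transversal, the trajectory is locally a smooth function of $(X_0,b,a)$, and countably many such local descriptions cover almost all the trajectories. For fixed $(b,a)$ the evolution is a Hamiltonian flow with elastic reflections. So it preserves the Poisson bracket, in which $\{y_i,v_i\}$ is twice the identity matrix.

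Let $s<t$ be two consecutive hits of the same point $y^*\in\Sigma_m$. Put $e=n^\perp$. Denote by $\zeta_s,\zeta_t$ the $e$-coordinates of the two hitting points, regarded as functions of $(X_0,b,a)$. Let $v_s$ be the internal velocity of the first molecule just after $s$, and $v_t$ that of the second molecule just before $t$.

The partial derivatives of a smooth function vanish almost everywhere on its zero set. Hence, for almost every return, $\zeta_t-\zeta_s$ has zero differential in $X_0$ and zero derivative in each $a_\kappa$. By density, its first variation vanishes for every smooth compactly supported perturbation of the potential.

\step2 Take the perturbation $\varphi((y-y^*)/\eps)$, where $\varphi\in C_c^\infty$ is supported away from the line $n\cdot y=0$. To first order, it gives small impulses to $v_i$ while $y_i$ is in its support. Impulses before the time $s$ act as a change of $X_0$, and do not contribute. For small $\eps$, the only impulses between $s$ and $t$ occur on the arc leaving $y^*$ at time $s$ and on the arc arriving there at time $t$.

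Let $\omega_s=e-\frac{e\cdot v_s}{n\cdot v_s}\,n$, and define $\omega_t$ in the same way. An impulse $w$ at time $t-t'$ shifts $\zeta_t$ by $t'\omega_t\cdot w+O(t'^2|w|)$. An impulse $w$ at time $s+t'$ does not change $\zeta_s$. However, the new arc, continued backwards, meets the slit at a point shifted by $-t'\omega_s\cdot w+O(t'^2|w|)$. Since $d\zeta_t=d\zeta_s$, it shifts $\zeta_t$ by this amount. Dividing the total variation by $\eps$ and letting $\eps\to0$, we obtain
\[
\int_0^\infty t'\,\omega_t\cdot\nabla\varphi(-t'v_t)\,dt'=\int_0^\infty t'\,\omega_s\cdot\nabla\varphi(t'v_s)\,dt'
\]
for all $\varphi$. Both sides are non-zero distributions supported on rays, so $v_t=-\alpha v_s$ with $\alpha>0$. Then $\omega_t=\omega_s$, the left side equals $\alpha^{-2}$ times the right side, and $\alpha=1$.

\step3 Thus almost every return satisfies both $\zeta_t=\zeta_s$ and $e\cdot v_t=-e\cdot v_s$. Almost everywhere on this set the differentials in $X_0$ satisfy the same two relations. Therefore
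\[
\{\zeta_t,e\cdot v_t\}=-\{\zeta_s,e\cdot v_s\}.
\]
Each bracket can be computed at the moment of the corresponding hit. They equal $2\omega_t\cdot e=2$ and $2\omega_s\cdot e=2$, respectively. This contradiction shows that returns have probability zero, and Fubini's theorem completes the proof.
\end{proof}

\begin{lem}\label{l:punch}
A slit system $\fm[m]$ without returns is a limit of mirror systems $\fm[E]$.
\end{lem}

\begin{proof}
Cut $\Sigma_m$ into pieces of length at most $\eps$. Include each piece in $E$ independently, with probability $1/(m+1)$. Fix $N$, $t$, $\phi$ and an initial density, and let $F(E)=\E\int_0^t\phi(X_s)\,ds$ for the system $\fm[E]$. Let $F$ be the same quantity for $\fm[m]$.

Run two independent trajectories with the same random set $E$, and reveal the status of a piece when it is first hit. Until some piece is hit for the second time, they have the law of two independent trajectories of $\fm[m]$. For the latter, all the hitting points up to time $t$ are almost surely distinct. Within one trajectory this is the absence of returns. Between the two it holds because the hitting points have non-atomic laws. So the probability of a repeated piece tends to zero with $\eps$.

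Hence the first two moments of $F(E)$ converge to $F$ and $F^2$, and $F(E)\to F$ in probability. Since countably many such quantities determine the convergence, the lemma follows.
\end{proof}

\subsection{Proof of the theorem}
\ 

\step1 For $l=1,2$ tile the plane by unit squares with sides parallel or orthogonal to $n_l$. Discard the squares which meet the ball $|r|\le m_0$, and let $\sigma_l$ be the indicator of the union of the remaining squares of the $l$-th tiling. Enumerate the remaining squares of both tilings as $Q_1,Q_2,\dots$

We construct systems $\fm_k$, $k\ge0$, with tame non-degenerate potentials $V^{(k)}$. The model $\fm_0$ has the intensities $\sigma_1,\sigma_2$ and a non-degenerate potential close to $V^0$, given by Lemma~\ref{l:generic}. In $\fm_{2j-1}$ the noise of the square $Q_j$ is replaced by slits. In $\fm_{2j}$ the slits are replaced by barriers, so $\fm_{2j}$ is again a model. At each step we apply Lemma~\ref{l:generic} once. We require that its perturbation at step $k$ has $C^{k+m_0}$ norm at most $2^{-k-2}\delta$.

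We also choose numbers $\eta_1\ge\eta_2\ge\dots>0$ and $N_1<N_2<\dots$ such that, with $\eta_0=1$, for all $k\ge1$:
\begin{align}
&h_N^{\fm_k}(\la,t)\le1/k\quad\text{if } N\ge N_k,\ (\la,t)\in\cK_k,\ \err_{V^{(k)}}(\la,t)\le\eta_k;\label{I1}\\
&|h_N^{\fm_k}-h_N^{\fm_{k-1}}|\le2^{-k}\quad\text{on }\cK_k\quad\text{if }N\le N_k;\label{I2}\\
&|\err_{V^{(k)}}-\err_{V^{(k-1)}}|\le2^{-k}\eta_{k-1}\quad\text{on }\cK_k.\label{I3}
\end{align}
At every step $\eta_k$ and $N_k$ are chosen before $\fm_k$.

\step2 Let $k=2j-1$. Apply Proposition~\ref{p:unif} to the model $\fm_{k-1}$, with $Q=Q_j$ and $\Sigma=\emptyset$. It gives a number $\eta$, which we decrease if necessary so that $\eta\le\eta_{k-1}$. Put $\eta_k=\eta$ and take $N_k>\max(N_{k-1},1/\eta_k)$, where $N_0=0$.

By Lemmas~\ref{l:approx}(i) and~\ref{l:cont}, the slit system $\fm_{k-1}[m]$ satisfies \eqref{I2} and \eqref{I3} strictly for some $m>1/\eta_k$. Perturb its potential by Lemma~\ref{l:generic}, so that it is non-degenerate and has no returns, and call the result $\fm_k$. By Lemma~\ref{l:approx}(ii), we can make the perturbation so small that \eqref{I2} and \eqref{I3} persist, and its $C^1$ norm is at most $\eta_k$.

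By Lemma~\ref{l:approx}(iii), $\fm_k$ is a limit of $\eta_k$-modifications of $\fm_{k-1}$ of type (a), all with the potential $V^{(k)}$. For each fixed $N$, Proposition~\ref{p:unif} and Lemma~\ref{l:cont} then give \eqref{I1}.

\step3 Let $k=2j$. Let $\fm$ be the model obtained from $\fm_{k-1}$ by deleting the slits, so that the noise of the square $Q_j$ is absent. Apply Proposition~\ref{p:unif} to $\fm$, with $\Sigma$ the union of these slits, and choose $\eta_k$ and $N_k$ as in Step~2.

By Lemmas~\ref{l:punch} and~\ref{l:approx}(iv), $\fm_{k-1}$ is a limit of models with the noise of $\fm$ and potentials $V^{(k-1)}+B$. Here $B$ is supported in $Q_j$, as close to $\Sigma$ as we wish. Take one that satisfies \eqref{I2} and \eqref{I3} strictly, with $B$ supported in the $\eta_k$-neighbourhood of $\Sigma$. Make its potential non-degenerate by a sufficiently small perturbation, and call the result $\fm_k$. This is an $\eta_k$-modification of $\fm$ of type (b), so \eqref{I1} holds.

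\step4 Barriers belonging to different squares of one tiling have disjoint supports. So the sum of all the barriers is at most $\delta/2$. This sum is locally finite and vanishes for $|r|\le m_0$. The small perturbations are summable in every $C^k$ norm, and their sum has $C^{m_0}$ norm at most $\delta/2$. Thus all the $V^{(k)}$ stay within $\delta$ of $V^0$. They converge, locally with all derivatives, to a smooth potential $V$ which satisfies the bounds of the theorem.

Fix $N$ and a bound for the energy. For large $k$, the corresponding trajectories of $\fm_k$ meet neither noise nor slits. Hence $\fm_k$ converges to the Hamiltonian system $\fm_\infty$ with the potential $V$.

Let $\la$ be a $C^2$ solution of \eqref{Euler} for the potential $V$ on $[0,t_*]\times\T$. Extend it so that $(\la,t)\in\cK_{k_0}$ for some $k_0$ and all $t\le t_*$. Since $\err_V(\la,t)=0$, inequalities \eqref{I3} give
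\[
\err_{V^{(k)}}(\la,t)\le\sum_{i>k}2^{-i}\eta_{i-1}\le\eta_k,\qquad k\ge k_0.
\]
Let $N_k\le N<N_{k+1}$ with $k\ge k_0$. Use \eqref{I1} at step $k$, \eqref{I2} at all the later steps, and Lemma~\ref{l:cont}. Together with \eqref{Liouv}, this yields
\[
\frac1N\Ent(f^N_t|\psi^N_t)=h_N^{\fm_\infty}(\la,t)\le\frac1k+\sum_{i>k}2^{-i},\qquad 0\le t\le t_* .
\]
Since $k\to\infty$ with $N$, this proves \eqref{main}.

Finally, under $\psi^N_t$ the variables $\xi_i$ are independent and have uniformly bounded small exponential moments. So the event $\mathcal A$ that the two sides of \eqref{LLN} differ by more than a fixed $\eps$ has $\psi_t^N$-probability at most $e^{-c_\eps N}$ for large $N$, with $c_\eps>0$. By the entropy inequality,
\[
\int_{\mathcal A}f^N_t\le\frac{\log2+\Ent(f_t^N|\psi_t^N)}{c_\eps N}\to0 .
\]
This proves \eqref{LLN}. \qed

\section{Relation to the Fourier law}\label{s:F}

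Corollary~\ref{c:heat} says that heat needs a time much longer than $N$ to cross the chain. The Fourier law predicts a time of order $N^2$, and we do not prove this. Proposition~\ref{p:unif} is obtained by compactness and gives no rate. Moreover, our scheme relies on a feature of the Euler scale. The limit equations depend only on the thermodynamic function $\Theta_V$, which thin barriers hardly change. A heat conductivity would depend on the dynamics of all the barriers.

Two features of the model are used in an essential way. First, the potentials alternate. The large forces produced by the barriers act inside the molecules and do not enter the currents $J_i$, which is why Proposition~\ref{p:unif} holds for barriers of arbitrary steepness. Second, the variables $r_j$ range over a non-compact space, so infinitely many families of barriers fit into one smooth potential. For a chain of rotators with smooth potentials there is no such room.

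Thus the theorem says nothing about a prescribed interaction, such as the cosine or the Fermi--Pasta--Ulam potential. It shows that smooth Newtonian dynamics with pair forces, at fixed density and with no stochastic input, can produce local equilibrium and the equations of hydrodynamics, and that potentials for which it does so are dense.

\end{document}
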